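\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\no}{\noindent}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The large flux limit]{The large flux limit of the moduli space of abelian Higgs vortices}
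\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}

A theorem of C.~H.~Taubes (\cite{Ta80}, \cite{JaTa80}) says that the $N$-vortex solutions of the critically coupled abelian Higgs model on the plane are classified by the zeros $p_1,\dots,p_N$ of the Higgs field $\phi$. The function $u=\log|\phi|^2$ is the unique solution of
\begin{equation}\label{taubes}
\De u=e^u-1+4\pi\sum_{j=1}^N\delta_{p_j},\qquad u\to0\ \text{ as }|z|\to\infty .
\end{equation}
The moduli space $\M_N$ is therefore the space of polynomials $P=\prod(z-p_j)$. The kinetic energy of the fields gives $\M_N$ a K\"ahler metric $g$, whose geodesics describe slowly moving vortices (\cite{Ma82}, \cite{Sam92}, \cite{St94}).

For $N\ge2$ no explicit expression for $g$ is known. Samols \cite{Sam92} expressed it through the expansion of $u$ at the points $p_j$, Chen and Manton \cite{ChMa05} described a K\"ahler potential in terms of $u$, and Manton and Speight \cite{MaSp03} found its asymptotic form for a fixed number of widely separated vortices.

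A different picture is expected when many vortices overlap. According to the \emph{wall vortex conjecture} of Bolognesi \cite{Bo05}, a vortex of large flux is a bag of constant magnetic field, separated from the vacuum by a thin wall. The rotationally symmetric case has been studied numerically in \cite{BoGu06} and by asymptotic expansions in \cite{PeWe20}. Bags of other shapes, and their zero modes, are discussed in \cite{BCGK14}. This raises the problem of finding the limit of $(\M_N,g)$ as $N\to\infty$. To our knowledge the problem has remained open, and the purpose of this article is to solve it.

The answer involves two classical objects. The first is the quadrature domain $\Om_P$ of the measure $4\pi\sum\delta_{p_j}$. This is an open set of area $4\pi N$, which we call the \emph{droplet} of $P$ (Definition \ref{droplet}). The second is the quadratic Wasserstein distance $W$. We normalize $g$ so that one vortex has mass $4\pi$, and write $d$ for its distance function. The main result (Theorem \ref{main}) is that
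\begin{equation}\label{formula}
\big|\,d(P_0,P_1)-W(\one_{\Om_{P_0}},\one_{\Om_{P_1}})\,\big|\le C\sqrt N
\end{equation}
for all $N$ and all $P_0,P_1\in\M_N$, where $C$ is an absolute constant. For comparison, translating a round bag by its own radius is a path of length $4\sqrt\pi\,N$. The order of the error is optimal (Proposition \ref{sharp}).

It follows that the rescaled moduli spaces approximate the Wasserstein space of probability densities bounded by $1$ (Corollary \ref{limit}). We also find the limit of the metric tensor for finitely many vortices of large multiplicity. It is given by the Bergman kernel of the droplet, when the droplet has smooth boundary (Theorem \ref{bergman}). The wall vortex picture itself is verified at critical coupling, without symmetry, in Proposition \ref{bags}. This last statement is the easy part of the problem, since (\ref{taubes}) is a penalized obstacle problem of a familiar kind (cf.\ \cite{KiSt80}).

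Let us point out the two main features of the proof of (\ref{formula}).

The first is that $d$ lies between two Wasserstein distances, with no error term: that of the energy densities and that of the zero sets (Propositions \ref{lower} and \ref{upper}). The lower bound is analogous to the product estimate of Sandier and Serfaty \cite{SaSe04}. The upper bound comes from an integral identity, in which the exponential nonlinearity gives both remainder terms the right sign.

The second is the way in which the gap between these bounds is closed. The gap can be of order $N$, because the zeros may be concentrated far inside the bag. We show that adding a Gaussian random polynomial to $P$ redistributes the zeros according to the energy density, while moving $P$ by only $O(\sqrt N)$ in $\M_N$. The idea of transporting the zeros of a Gaussian analytic function by means of their potential is due to Sodin and Tsirelson \cite{SoTs06}.

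Section \ref{moduli} contains the definitions and the two exact inequalities. Formula (\ref{formula}) is proved in section \ref{distance}, and section \ref{wall} treats the limit $N\to\infty$. The standard expression for $g$ is derived in the appendix (section \ref{appendix}).

\section{Vortices, droplets, and transport}\label{moduli}

We write $\p=\p/\p z$ and $\pb=\p/\p\bar z$, so that $\De=4\p\pb$. A vector field is regarded as a complex function $J$, so that $\dv J=2\Re\p J$. Integrals are over $\C$ with respect to area unless indicated otherwise, and $D(z,r)$ denotes an open disc.

For $P\in\M_N$ let $\mu_P=4\pi\sum\delta_{p_j}$, let $u$ be the solution of (\ref{taubes}), and put
\[
w=1-e^u,\qquad H=\log|P|^2-u .
\]
The magnetic field is $w/2$. By \cite{JaTa80}, chapter III, $H$ is smooth, $u$ and its derivatives decay exponentially at infinity, and
\begin{equation}\label{basic}
\De H=w,\qquad 0<w\le1,\qquad \int w=4\pi N .
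\end{equation}
Up to a factor of $4$, the energy density is the smooth positive function
\begin{equation}\label{energy}
E=E_P=w^2+e^u|\nabla u|^2=w+\De e^u .
\end{equation}
Its integral is also $4\pi N$. We shall often use the function
\[
F(s)=e^s-1-s\ \ge0 .
\]

A tangent vector at $P$ is a polynomial $Q=\dot P$ of degree less than $N$. With $f=Q/P$, its squared length is
\begin{equation}\label{metric}
g_P(Q)=4\min_\chi\int\big(e^u|f+\chi|^2+|\nabla\chi|^2\big),
\end{equation}
where $\chi$ runs over complex functions in $W^{1,2}_{\rm loc}$ (see the appendix). The minimizer $\chi$ is smooth, and the variation of $H$ in the direction $Q$ is $\dot H=-2\Re\chi$. Put
\[
\eta=f+\chi,\qquad h=4\pb\chi .
\]
Then $\dot u=2\Re\eta$, and $e^u\eta$ is smooth because $e^uf=Q\bar Pe^{-H}$. The Euler--Lagrange equation and the identity $\int|\nabla\chi|^2=4\int|\pb\chi|^2$ give
\begin{equation}\label{heq}
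\p h=e^u\eta,\qquad
g_P(Q)=\int\big(|h|^2+4e^u|\eta|^2\big)=\int\big(|h|^2+4e^{-u}|\p h|^2\big).
\end{equation}

For positive measures $\mu,\nu$ of equal mass and with finite second moments, let
\[
W(\mu,\nu)^2=\min\int|x-y|^2\,d\gamma(x,y),
\]
the minimum being over measures $\gamma$ with marginals $\mu,\nu$. We do not normalize the mass, and we identify a density with the measure that it defines. Our reference for $W$ is \cite{AGS08}.

\begin{definition}\label{droplet}
Let $U=U_P$ be the largest function such that $U\le0$ and $\De U\ge\mu_P-1$. The droplet of $P$ is the open set $\Om_P=\{U<0\}$.
\end{definition}

It is known (\cite{Sak82}, \cite{Gu90}) that $U$ exists, has compact support, and satisfies
\begin{equation}\label{obstacle}
\De U=\mu_P-\one_{\Om_P}.
\end{equation}
In particular $\Om_P$ has area $4\pi N$. If the discs $D(p_j,2)$ are disjoint, then $\Om_P$ is their union. If all $p_j$ lie in $D(0,R)$, then $\Om_P\subset D(0,R+2\sqrt N)$ (\cite{Sak98}).

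\begin{proposition}\label{lower}
We have $W(E_{P_0},E_{P_1})\le d(P_0,P_1)$.
\end{proposition}

\begin{proof}
Consider a smooth path in $\M_N$. By (\ref{energy}) and (\ref{heq}),
\[
\dot E=2\Re\big(\De(e^u\eta)-\p h\big)=-\dv J,
\qquad J=wh-4\eta\,\pb e^u .
\]
The Cauchy--Schwarz inequality gives
\[
|J|^2\le\big(w|h|+2e^u|\nabla u|\,|\eta|\big)^2\le E\,\big(|h|^2+4e^u|\eta|^2\big),
\]
so $\int|J|^2/E\le g_P(\dot P)$. For a solution of the continuity equation $\dot E+\dv J=0$, the distance $W$ between the endpoints is at most $\int(\int|J|^2/E)^{1/2}dt$ (\cite{AGS08}, Theorem 8.3.1).
\end{proof}

\begin{proposition}\label{upper}
If the zeros $p_j$ move with velocities $c_j$, then
\[
g_P(\dot P)\le4\pi\sum|c_j|^2 ,
\]
and the inequality is strict unless all $c_j$ are equal. Consequently
$d(P_0,P_1)\le W(\mu_{P_0},\mu_{P_1})$.
\end{proposition}

\begin{proof}
The zeros need not be distinct. We have $f=-\sum c_j/(z-p_j)$, so that, as distributions,
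\begin{equation}\label{dbar}
4\pb\eta=h-4\pi\sum c_j\delta_{p_j}.
\end{equation}
By (\ref{heq}), $g_P(\dot P)=\int(|h|^2+4\bar\eta\,\p h)$. Since $\eta$ and $h$ are square integrable near infinity, we may integrate by parts, and we obtain
\begin{equation}\label{local}
g_P(\dot P)=4\pi\sum\bar c_j\,h(p_j).
\end{equation}
This is the localization formula of \cite{Sam92}.

Let $k$ be a smooth function with compact support such that $e^{-u}|\p k|^2$ is integrable. We claim that
\begin{equation}\label{identity}
\begin{split}
\int\big(|wk|^2+4e^{-u}|\p(wk)|^2\big)
&=4\pi\sum|k(p_j)|^2\\
&\quad+4\int\big(F(-u)|\p k|^2+F(u)|\pb k|^2\big).
\end{split}
\end{equation}
Write $F=F(u)$. Then $F\in W^{1,1}_{\rm loc}$, $\pb F=-w\,\pb u$, and $\De F=E-\mu_P$. As $\p(wk)=w\,\p k-ke^u\p u$, the left hand side of (\ref{identity}) equals
\begin{equation}\label{expanded}
\int\big(E|k|^2+4e^{-u}w^2|\p k|^2+8\Re(\bar k\,\p k\,\pb F)\big).
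\end{equation}
Integration by parts gives
\begin{align*}
\int8\Re(\bar k\,\p k\,\pb F)&=-8\int F\,\big(|\p k|^2+\Re(\bar k\,\p\pb k)\big),\\
\int E|k|^2-4\pi\sum|k(p_j)|^2&=4\int F\,\big(|\p k|^2+|\pb k|^2+2\Re(\bar k\,\p\pb k)\big).
\end{align*}
We substitute these in (\ref{expanded}) and use $e^{-u}w^2=F(u)+F(-u)$. This proves (\ref{identity}).

Now take $k=h/w$. Locally $|\p k|=O(e^{u/2})$, by (\ref{heq}). Apply (\ref{identity}) to $k(z)\zeta(z/R)$, where $\zeta$ is a cutoff function equal to $1$ near $0$, and let $R\to\infty$. The left hand side tends to $g_P(\dot P)$. By Fatou's lemma, (\ref{local}), and $k(p_j)=h(p_j)$, we find
\begin{align*}
4\pi\sum|c_j|^2-g_P(\dot P)&\ge4\pi\sum|c_j-k(p_j)|^2\\
&\quad+4\int\big(F(-u)|\p k|^2+F(u)|\pb k|^2\big).
\end{align*}
The right hand side is nonnegative. It vanishes only if $k$ is constant and equal to every $c_j$.

Finally, $W(\mu_{P_0},\mu_{P_1})$ is attained by a matching of the zeros of $P_0$ with those of $P_1$. Moving matched zeros along straight lines at constant speed gives a path of length at most $W(\mu_{P_0},\mu_{P_1})$.
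\end{proof}

\section{A formula for the distance}\label{distance}

In this section $c$ and $C$ denote positive absolute constants, whose values may change from line to line. In particular they are independent of $N$ and $P$.

\begin{theorem}\label{main}
For all $N\ge1$ and all $P_0,P_1\in\M_N$ we have
\begin{gather}
0\le d(P_0,P_1)-W(E_{P_0},E_{P_1})\le C\sqrt N,\label{main1}\\
\big|\,d(P_0,P_1)-W(\one_{\Om_{P_0}},\one_{\Om_{P_1}})\,\big|\le C\sqrt N .\label{main2}
\end{gather}
\end{theorem}

\begin{remark}
{\bf (i)} Nothing is assumed about the positions or multiplicities of the zeros, or about the regularity of the droplets.

\no{\bf (ii)} In view of section \ref{moduli}, the task is to find, near any $P$, a polynomial $P+Q$ whose zeros are distributed like $E_P$. This requires (a) an estimate for $d(P,P+Q)$, given in Lemma \ref{disc}; (b) an estimate for $W$ in terms of potentials, given in Lemma \ref{transport}; and (c) enough polynomials $Q$ which are large where $|\phi|$ is small, given in Lemma \ref{peak}.
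\end{remark}

Fix $P\in\M_N$. Let $V$ be the space of polynomials of degree at most $N-3$ (so $V=0$ if $N\le2$), with the Hilbert norm
\[
\|Q\|^2=\int|Q|^2e^{-H}.
\]
This is finite because $e^{-H}\sim|z|^{-2N}$ at infinity.

The first lemma uses the usual variational description of the potential of a K\"ahler quotient (cf.\ \cite{HKLR87}, \cite{ChMa05}).

\begin{lemma}\label{disc}
For $Q\in V$ we have
$\displaystyle\frac1{2\pi}\int_0^{2\pi}d(P,P+e^{it}Q)\,dt\le4\|Q\|$.
\end{lemma}

\begin{proof}
For $\sigma=\sigma_1+i\sigma_2\in\C$ let $P_\sigma=P+\sigma Q$, and let $u_\sigma,H_\sigma$ be the corresponding functions. Put $r_\sigma=|P_\sigma|^2e^{-H}$. Then $r_\sigma-e^u=O(|z|^{-3})$, so
\[
I(\sigma,y)=\int\big(\tfrac12|\nabla y|^2+r_\sigma e^{-y}-e^u+ye^u\big)
\]
is a smooth function on $\C\times W^{2,2}(\C,\R)$. It is convex in $y$, with Euler--Lagrange equation $\De y=e^u-r_\sigma e^{-y}$. This equation is satisfied by $y_\sigma=H_\sigma-H$, which is a smooth function of $\sigma$ with values in $W^{2,2}$ (see the appendix). Thus $K(\sigma)=I(\sigma,y_\sigma)$ satisfies $K(0)=0$ and $K(\sigma)\le I(\sigma,0)$. Averaging over a circle, we obtain
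\begin{equation}\label{average}
\frac1{2\pi}\int_0^{2\pi}K(se^{it})\,dt\le s^2\|Q\|^2 .
\end{equation}

Let $f,\chi,\eta$ correspond to the tangent vector $Q$ at $P_\sigma$, so that $\p y_\sigma/\p\sigma_1=-2\Re\chi$. As $y_\sigma$ is a critical point, its second derivative does not contribute to that of $K$, and we find
\[
\frac{\p^2K}{\p\sigma_1^2}=\int\Big(4|\nabla\Re\chi|^2+e^{u_\sigma}\big(4(\Re\eta)^2+2|f|^2-4(\Re f)^2\big)\Big).
\]
For $\p^2K/\p\sigma_2^2$ we multiply $f,\chi,\eta$ by $i$. Adding the two expressions gives
\[
\De_\sigma K=g_{P_\sigma}(Q)=:\lambda(\sigma).
\]

By Jensen's formula, the left hand side of (\ref{average}) is equal to
$\frac1{2\pi}\int_{|\sigma|<s}\lambda\log(s/|\sigma|)$. Using the radius $es$, we deduce that
\[
A(s):=\int_{|\sigma|<s}\lambda\le2\pi e^2s^2\|Q\|^2 .
\]
Hence
\[
\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^1\lambda(se^{it})\,ds\,dt
=\frac1{2\pi}\Big(A(1)+\int_0^1\frac{A(s)}{s^2}\,ds\Big)\le2e^2\|Q\|^2 .
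\]
The inner integral is at least $d(P,P+e^{it}Q)^2$, and $2e^2<16$.
\end{proof}

The next lemma combines two known types of estimate. For $a=0$ it compares $W$ with a weighted $H^{-1}$ norm (cf.\ \cite{Pe18}). For $m=0$ it is a form of the comparison with the Zolotarev distance (cf.\ \cite{Ri09}).

\begin{lemma}\label{transport}
Let $\mu,\nu$ have equal mass and finite second moments, and let $\omega$ be a positive density with $\omega\le\mu+\nu$. If $\mu-\nu=\De a+\dv m$ as distributions, then
\[
W(\mu,\nu)\le3\Big(\int|a|\Big)^{1/2}+6\Big(\int\frac{|m|^2}{\omega}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that the right hand side is finite. An optimal plan is concentrated on the pairs $(x,y)$ such that $y$ is a subgradient at $x$ of a certain proper lower semicontinuous convex function $\Psi$ (\cite{AGS08}, chapter 6). The Moreau envelope $\Psi_1(s)=\min_x(\Psi(x)+\frac12|s-x|^2)$ is of class $C^{1,1}$, with $0\le D^2\Psi_1\le1$, and $\nabla\Psi_1(x+y)=y$ for all such pairs. Put
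\[
\theta(s)=\tfrac12|s|^2-\tfrac12\Psi_1(2s).
\]
Then $-1\le D^2\theta\le1$ and $\nabla\theta(\frac{x+y}2)=\frac{x-y}2$. Expanding about the midpoint, we obtain
\[
\theta(x)-\theta(y)\ge\tfrac14|x-y|^2,\qquad
|\nabla\theta(x)|,\ |\nabla\theta(y)|\le|x-y| .
\]
With $W=W(\mu,\nu)$, it follows that $\int|\nabla\theta|^2\omega\le2W^2$ and
\[
\tfrac14W^2\le\int\theta\,d(\mu-\nu)=\int(a\,\De\theta-m\cdot\nabla\theta)
\le2\int|a|+\sqrt2\,W\Big(\int\frac{|m|^2}\omega\Big)^{1/2}.
\]
The equality here is obtained by cutting off $\theta$ at scale $R$ and mollifying. The resulting test functions have uniformly bounded second derivatives, and $(1+|z|)|m|$ is integrable, so dominated convergence applies. Solving the quadratic inequality for $W$ gives the result.
\end{proof}

Let $\{Q_i\}$ be an orthonormal basis of $V$, and put
\[
\beta=\sum|Q_i|^2e^{-H},\qquad
\D=\{z\in\C\mid e^u<\tfrac12\text{ on }D(z,6)\}.
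\]
Thus $\int\beta\le N$, and $\beta(z)$ is the maximum of $|Q(z)|^2e^{-H(z)}$ over $\|Q\|\le1$. By (\ref{basic}), the area of $\D$ is at most $8\pi N$.

\begin{lemma}\label{peak}
{\rm(1)} We have $\beta\ge c$ on $\D$.

{\rm(2)} We have $\int_{\C\setminus\D}|u|\le CN$.
\end{lemma}

\begin{proof}
On any disc $D(z_0,7)$ we can write
\begin{equation}\label{frame}
H=\log|G|^2+b,\qquad |b|+|\nabla b|\le C,
\end{equation}
with $G$ holomorphic and nowhere zero. Indeed $0<\De H\le1$, so we may take for $b$ the logarithmic potential of the restriction of $\De H$ to this disc.

(1) We use H\"ormander's theorem in the following form (see \cite{De82}). Let $\varphi$ be subharmonic on $\C$, with $\De\varphi\ge\frac14$ near the support of $\alpha\in C_c^\infty(\C)$. Then $\pb s=\alpha$ has a solution with $\int|s|^2e^{-\varphi}\le C\int|\alpha|^2e^{-\varphi}$.

Let $z_0\in\D$; after a translation, $z_0=0$. Define
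\[
\kappa=
\begin{cases}
\log36+|z|^2/36-1 &\text{if }|z|\le6\\
\log|z|^2 &\text{if }|z|\ge6
\end{cases}
\]
and $\varphi=H+\log|z|^2-2\kappa$. Then $\varphi$ is subharmonic on $\C$, we have $\De\varphi\ge\frac12-\frac29>\frac14$ on $D(0,6)$, and
\[
e^{-\varphi}\ge c\,(1+|z|^2)\,e^{-H}.
\]
Let $\zeta$ be a fixed cutoff function supported in $D(0,2)$ and equal to $1$ on $D(0,1)$. By (\ref{frame}), we can solve $\pb s=G\,\pb\zeta$ with $\int|s|^2e^{-\varphi}\le C$. Near $0$ the function $s$ is holomorphic and $e^{-\varphi}$ is not integrable, so $s(0)=0$. The entire function $Q=\zeta G-s$ therefore satisfies
\[
|Q(0)|^2e^{-H(0)}\ge c,\qquad\int|Q|^2(1+|z|^2)e^{-H}\le C .
\]
The second inequality forces $Q$ to be a polynomial of degree at most $N-3$. Hence $\beta(0)\ge c$.

(2) Where $e^u\ge\frac12$ we have $|u|\le2w$, so this set contributes at most $8\pi N$. It remains to consider the bounded set $Z=\{e^u<\frac12\}\setminus\D$. Choose a maximal set of points $z_i\in Z$ with mutual distances at least $2$.

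In the notation of (\ref{frame}) we have $e^{u/2}=|P/G|\,e^{-b/2}\le1$. Cauchy's estimate for $P/G$ shows that $e^{u/2}$ is $C$-Lipschitz. Hence $\int_{D(z_i,1)}w\ge c$, and the number of points $z_i$ is at most $CN$.

As $z_i\notin\D$, there is a point $y_i\in D(z_i,6)$ with $u(y_i)\ge-\log2$. The function $u+\frac14|z-y_i|^2$ is subharmonic and $u\le0$, so the mean value inequality gives $\int_{D(y_i,8)}|u|\le C$. These discs cover $Z$.
\end{proof}

We can now combine the three lemmas.

\begin{proof}[Proof of Theorem \ref{main}]
\ \par
\no{\em Step 1: The zeros of $P+Q$.}

For $Q\in V$ put $\psi=\log|P+Q|^2-H$ and $f=Q/P$. Then $\De\psi=\mu_{P+Q}-w$, so by (\ref{energy})
\[
\mu_{P+Q}-E_P=\De(\psi+1-e^u).
\]
Since $e^\psi=e^u+2\Re(e^uf)+|Q|^2e^{-H}$, we have
\[
\psi+1-e^u=a+2\Re(e^uf),\qquad a=|Q|^2e^{-H}-F(\psi).
\]
Moreover $\De(2\Re(e^uf))=\dv m$, where $m=4f\,\pb e^u$, and
\[
|m|^2=4|f|^2e^{2u}|\nabla u|^2\le4|Q|^2e^{-H}E_P .
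\]
Lemma \ref{transport}, with $\omega=E_P$, gives
\begin{equation}\label{zeros}
W(\mu_{P+Q},E_P)\le15\|Q\|+3\Big(\int F(\psi)\Big)^{1/2}.
\end{equation}

\no{\em Step 2: Random choice of $Q$.}

Let $Q=\sum\xi_iQ_i$, where the $\xi_i$ are independent complex Gaussian variables with $\Ex|\xi_i|^2=1$. Then $\Ex\|Q\|^2\le N$. The law of $Q$ is invariant under multiplication by $e^{it}$, so Lemma \ref{disc} gives
\begin{equation}\label{meand}
\Ex\,d(P,P+Q)\le4\sqrt N .
\end{equation}

At each point, $Qe^{-H/2}$ is a complex Gaussian variable of variance $\beta$, and $\Ex\,e^\psi=e^u+\beta$. The average of $\log|P+e^{it}Q|$ over $t$ is $\max(\log|P|,\log|Q|)$. Also $\Ex\log|\xi_i|^2$ is minus Euler's constant, which exceeds $-1$. Hence $\Ex\,\psi\ge\max(u,\log\beta-1)$, and
\[
\Ex\,F(\psi)\le\beta+\min(|u|,\,1-\log\beta).
\]
We use the second entry of the minimum on $\D$ and the first entry elsewhere. Lemma \ref{peak} then gives $\Ex\int F(\psi)\le CN$.

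Together with (\ref{zeros}) and (\ref{meand}), this shows that some $P'=P+Q$ satisfies
\begin{equation}\label{spread}
d(P,P')+W(\mu_{P'},E_P)\le C\sqrt N .
\end{equation}

\no{\em Step 3: Proof of (\ref{main1}).}

The lower bound is Proposition \ref{lower}. Choose $P_0',P_1'$ as in (\ref{spread}). By Proposition \ref{upper} and the triangle inequality,
\begin{align*}
d(P_0,P_1)&\le d(P_0,P_0')+W(\mu_{P_0'},\mu_{P_1'})+d(P_1',P_1)\\
&\le W(E_{P_0},E_{P_1})+C\sqrt N .
\end{align*}

\no{\em Step 4: Proof of (\ref{main2}).}

It suffices to prove that $W(E,\one_\Om)\le C\sqrt N$, where $E=E_P$ and $\Om=\Om_P$. The function $u$ is a competitor in Definition \ref{droplet}, so $u\le U\le0$. The difference $u-U$ is of class $C^1$, decays exponentially, and satisfies
\begin{equation}\label{difference}
\De(u-U)=\one_\Om-w .
\end{equation}
Multiplying by $U-u$ and integrating, we obtain
\begin{equation}\label{penalty}
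\int|\nabla(u-U)|^2+\int_{\C\setminus\Om}|u|\,w
=\int_\Om(U-u)e^u\le\int_\Om|u|e^u\le\frac{4\pi N}e .
\end{equation}

By (\ref{energy}) and (\ref{difference}), $E-\one_\Om=\dv m$ with $m=\nabla e^u-\nabla(u-U)$. Since $|\nabla e^u|^2\le E$, we have
\[
|m|^2\le(E+1)\big(1+|\nabla(u-U)|^2\big).
\]
Outside $\Om$ we have $\nabla U=0$, so there $m=-w\nabla(u-U)$ and $|m|^2\le E\,|\nabla(u-U)|^2$. With $\omega=E+\one_\Om$ it follows that
\[
\int|m|^2/\omega\le4\pi N(1+1/e).
\]
Lemma \ref{transport}, with $a=0$, completes the proof.
\end{proof}

The error term in (\ref{main2}) cannot be improved:

\begin{proposition}\label{sharp}
For every even $N$ there exist $P_0,P_1\in\M_N$ such that
$W(\one_{\Om_{P_0}},\one_{\Om_{P_1}})-d(P_0,P_1)\ge c\sqrt N$.
\end{proposition}

\begin{proof}
Let $\ell$ be the length of the path in $\M_2$ with zeros $\pm s$, $3\le s\le4$. By Proposition \ref{upper}, $\ell<\sqrt{8\pi}$. For $N=2n$ and $L>12$, consider the path with zeros $jL\pm s$ ($1\le j\le n$), and let $P_0,P_1$ be its endpoints.

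Both droplets are unions of disjoint discs of radius $2$. The integrals over them of the $1$-Lipschitz function $\operatorname{dist}(\Re z,L\Z)$ differ by $8\pi n$. Hence $W(\one_{\Om_{P_0}},\one_{\Om_{P_1}})\ge\sqrt{8\pi n}$.

Let $u_j,\chi_j,\eta_j,h_j$ be the functions belonging to the $j$-th pair alone. The maximum principle gives $u\le u_j$. Taking $\chi=\sum\chi_j$ in (\ref{metric}), we obtain
\[
g_P(\dot P)\le\int\Big(\big|\textstyle\sum h_j\big|^2+4\big(\sum e^{u_j/2}|\eta_j|\big)^2\Big).
\]
The summands are translates of fixed $L^2$ functions, so the cross terms tend to $0$ as $L\to\infty$. The speed of the path is bounded independently of $L$, by Proposition \ref{upper}. Therefore $\limsup_{L\to\infty}d(P_0,P_1)\le\ell\sqrt n$, and it suffices to take $L$ large.
\end{proof}

\section{Relation with wall vortices}\label{wall}

We now let $N\to\infty$. For $P\in\M_N$ we use the rescaled objects
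\[
\hat\mu_P=\frac1N\sum\delta_{p_j/\sqrt{4\pi N}},\qquad
\hat\Om_P=\frac{\Om_P}{\sqrt{4\pi N}},\qquad
\hat w_P(z)=w(\sqrt{4\pi N}\,z),
\]
each of which has total mass $1$. Let $\K$ be the set of probability densities $\rho\le1$ on $\C$ with finite second moment, equipped with the distance $W$.

\medskip
\no{\em (i) The limit of the fields.}

\begin{proposition}\label{bags}
Suppose that $P_N\in\M_N$, and that the measures $\hat\mu_{P_N}$ are supported in a fixed disc and converge weakly to $\mu$. Then there is a unique compactly supported pair $(U,\rho)$ such that
\begin{equation}\label{complement}
\De U=\mu-\rho,\qquad U\le0,\qquad0\le\rho\le1,\qquad U(1-\rho)=0\ \text{ a.e.}
\end{equation}
We have $\one_{\hat\Om_{P_N}}\to\rho$ in $\K$, and $\hat w_{P_N}\to\rho$ weakly. If the support of $\mu$ has area zero, then $\rho$ is the characteristic function of a set, and $\hat w_{P_N}\to\rho$ in $L^1$.
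\end{proposition}

\begin{proof}
Two solutions of (\ref{complement}) satisfy
\[
\int|\nabla(U_1-U_2)|^2=\int\big(U_1(1-\rho_2)+U_2(1-\rho_1)\big)\le0,
\]
which proves uniqueness.

The sets $\hat\Om_{P_N}$ lie in a fixed disc. Along a subsequence their characteristic functions converge weak-$*$ in $L^\infty$, hence in $\K$, to some $\rho$. By (\ref{obstacle}), the logarithmic potential of $\hat\mu_{P_N}-\one_{\hat\Om_{P_N}}$ is nonpositive and vanishes outside $\hat\Om_{P_N}$. These potentials converge in $L^1$ to the potential $U$ of $\mu-\rho$, and (\ref{complement}) holds in the limit. By uniqueness the whole sequence converges.

For $\zeta\in C_c^\infty(\C)$, (\ref{difference}) and (\ref{penalty}) give
\[
\Big|\int(\hat w_{P_N}-\one_{\hat\Om_{P_N}})\,\zeta\Big|\le CN^{-1/2}\|\nabla\zeta\|_{L^2},
\]
so $\hat w_{P_N}\to\rho$ weakly.

Away from the support of $\mu$ we have $U\in W^{2,2}_{\rm loc}$, so there $\rho=-\De U$ vanishes a.e.\ on $\{U=0\}$. If this support has area zero, then $\rho=\one_{\{U<0\}}$. Since $0\le\hat w_{P_N}\le1$ and the masses agree, we conclude that
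$\int|\hat w_{P_N}-\rho|=2\int\rho\,(1-\hat w_{P_N})\to0$.
\end{proof}

The last assertion is the wall vortex picture: in the limit $|\phi|=0$ inside the bag and $|\phi|=1$ outside.

\medskip
\no{\em (ii) The limit of the metric space.}

\begin{corollary}\label{limit}
{\rm(1)} The map $P\mapsto\one_{\hat\Om_P}$ from $(\M_N,d/4\pi N)$ to $\K$ changes distances by at most $C/\sqrt N$.

{\rm(2)} Every $\rho\in\K$ is the limit of $\one_{\hat\Om_{P_N}}$ for some sequence $P_N\in\M_N$.

{\rm(3)} Suppose that the images of $P_N^0,P_N^1\in\M_N$ converge to $\rho_0,\rho_1\in\K$. Let $P_N^t$, $0\le t\le1$, be a minimizing geodesic of constant speed between them. Then the images of $P^t_N$ converge weakly to the point $\rho_t$ of the Wasserstein geodesic from $\rho_0$ to $\rho_1$.
\end{corollary}

\begin{proof}
(1) This is (\ref{main2}), since the rescaling divides $W$ by $4\pi N$.

(2) If $\rho$ has compact support, choose $P_N$ as in Proposition \ref{bags} with $\mu=\rho$. The solution of (\ref{complement}) is then $(0,\rho)$. A general $\rho\in\K$ is the limit as $R\to\infty$ of the densities $\rho\one_{D(0,R)}+\epsilon_R(1-\rho)\one_{D(0,1)}$, where $\epsilon_R\to0$ is chosen to make the mass $1$.

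(3) By (1) the images of $P_N^t$ have bounded second moments, so they are tight. By (1) and the lower semicontinuity of $W$, any weak limit $\nu$ satisfies
\[
W(\rho_0,\nu)\le tW(\rho_0,\rho_1),\qquad W(\nu,\rho_1)\le(1-t)W(\rho_0,\rho_1).
\]
The geodesic between absolutely continuous measures is unique (\cite{AGS08}, chapters 6 and 7), so $\nu=\rho_t$.
\end{proof}

For example, let $\rho_0$ be the characteristic function of a disc, and let $\rho_1$ be that of its image under the linear map $\operatorname{diag}(s,1/s)$, where $s>1$. Then $\rho_t$ has the constant value
\[
\big(1+t(1-t)(s+s^{-1}-2)\big)^{-1}
\]
on an ellipse, and this is less than $1$ for $0<t<1$. Thus the limit of the shortest paths between two bags need not consist of bags. The same phenomenon was found for incompressible fluid drops by Liu, Pego and Slep\v cev \cite{LPS19}.

\medskip
\no{\em (iii) The limit of the metric tensor.}

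Fix distinct points $a_1,\dots,a_n$, positive integers $m_1,\dots,m_n$, and $c_1,\dots,c_n\in\C$. Let $U$ and $\Om$ belong to the polynomial $\prod(z-a_j)^{m_j}$. For $k=1,2,\dots$ place a vortex of multiplicity $km_j$ at $\sqrt k\,a_j$, and give it the velocity $c_j$. Let $g_k$ be the squared length of this tangent vector. From now on constants may depend on these fixed data.

\begin{theorem}\label{bergman}
Suppose that $\Om$ is bounded by finitely many disjoint smooth Jordan curves, and let $B_\Om$ be its Bergman kernel. Then
\[
\lim_{k\to\infty}\frac{g_k}k=16\pi^2\sum_{i,j}m_im_j\,c_i\bar c_j\,B_\Om(a_i,a_j).
\]
\end{theorem}

\begin{proof}
The right hand side is $\|T\|^2$, where $T$ is the functional
$T(G)=4\pi\sum m_jc_jG(a_j)$ on square integrable holomorphic functions on $\Om$. Let $u,\eta,h$ belong to the $k$-th configuration. Its droplet is $\sqrt k\,\Om$, and Definition \ref{droplet} gives $u(\sqrt k\,z)\le kU(z)$.

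For the upper bound, put $h_k(z)=h(\sqrt k\,z)$. By (\ref{heq}) and Proposition \ref{upper},
\[
\int|h_k|^2\le g_k/k\le C,\qquad\int e^{-kU}|\p h_k|^2\le Ck .
\]
Pass to a subsequence along which $g_k/k$ tends to its upper limit $\Lambda$ and $h_k$ converges weakly in $L^2$ to some $h_\infty$. Then $\int|h_\infty|^2\le\Lambda$. Also $\bar h_\infty$ is holomorphic on $\Om$, because $U<0$ there.

On a small disc $D$ centred at $a_j$ we have $e^U\le\min(\frac12,C|z-a_j|^2)$. By the Cauchy--Pompeiu formula, $h_k(a_j)$ differs from the mean of $h_k$ over $D$ by at most
\[
C\int_D\frac{|\p h_k|}{|z-a_j|}
\le C\sqrt k\,\Big(\int_D\frac{e^{kU}}{|z-a_j|^2}\Big)^{1/2}\le C\sqrt k\,2^{-k/2}.
\]
Hence $h_k(a_j)\to h_\infty(a_j)$. Now (\ref{local}) gives $\Lambda=|T(\bar h_\infty)|\le\|T\|\sqrt\Lambda$, that is, $\Lambda\le\|T\|^2$.

For the lower bound, let $G$ be holomorphic near $\bar\Om$, and let $\zeta\in C_c^\infty(\C)$ agree with $G$ near $\bar\Om$. Put $\zeta_k(z)=\zeta(z/\sqrt k)$. There is a $\delta>0$ such that discs of radius $\delta\sqrt k$ centred on the support of $\pb\zeta_k$ do not meet the droplet. On these discs $|u|$ is subharmonic. Its mean over them is bounded, by (\ref{penalty}) and the inequality $|u|\le1+2|u|w$. Thus $u$ is bounded on the support of $\pb\zeta_k$, uniformly in $k$.

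Testing (\ref{dbar}) against $\zeta_k$ and using (\ref{heq}), we obtain
\[
k\,|T(G)|=\Big|\int(h\zeta_k+4\eta\,\pb\zeta_k)\Big|
\le\sqrt{g_k}\,\big(\sqrt k\,\|\zeta\|_{L^2}+C_\zeta\big).
\]
We can choose $\zeta$ with $\|\zeta\|_{L^2}$ arbitrarily close to $\|G\|_{L^2(\Om)}$. Hence
\[
\liminf g_k/k\ge|T(G)|^2/\|G\|^2_{L^2(\Om)}.
\]
As $\Om$ has smooth boundary, such functions $G$ are dense in the Bergman space, and the theorem follows.
\end{proof}

The limit is $\int_\Om|G|^2$, where $G$ is the holomorphic function representing $T$. The vector field $\bar G$ has zero divergence and zero curl. In this sense, vortices of large multiplicity have the kinetic energy of an incompressible irrotational fluid filling the bag. We make no assertion here about the convergence of geodesics which are not minimizing.

\section{Appendix: The metric in polynomial coordinates}\label{appendix}

The material of this section is standard (\cite{Sam92}, \cite{St94}). We include it to fix the normalization, and to show that (\ref{metric}) remains valid when zeros coincide.

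With $D=d-iA$, the vortex corresponding to $P$ can be written as
\[
\phi=Pe^{-H/2},\qquad A_{\bar z}=\tfrac i2\,\pb H .
\]
Then $D_{\bar z}\phi=0$, and the remaining vortex equation is
\begin{equation}\label{Heq}
\De H=1-|P|^2e^{-H}.
\end{equation}

Let $P$ vary in a bounded open set. Choose a nonnegative $\zeta\in C^\infty_c(\C)$ which is at least $1$ on a disc containing all the zeros, and write $H=\log(|P|^2+\zeta)+y$. Then $y\in W^{2,2}$, and (\ref{Heq}) is a smooth equation for $y$ with values in $L^2$. Its linearization $\De-e^u:W^{2,2}\to L^2$ is invertible, because $e^u$ is positive almost everywhere and tends to $1$ at infinity. By the implicit function theorem and elliptic regularity, $y$ depends smoothly on $P$, and $H$ is smooth in $(P,z)$. In the situation of Lemma \ref{disc} the variation of $\log(|P|^2+\zeta)$ is $O(|z|^{-3})$, together with its derivatives, so $H_\sigma-H$ is smooth with values in $W^{2,2}$.

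Let $Q=\dot P$ and $f=Q/P$. We vary the fields in the direction $Q$ and add an infinitesimal gauge transformation $\alpha$. With $\chi=-\frac12\dot H+i\alpha$, the result is
\[
\dot\phi=\phi\,(f+\chi),\qquad\dot A_{\bar z}=-i\,\pb\chi .
\]
The linearization of (\ref{Heq}) is the real part of
\begin{equation}\label{chi}
\De\chi=e^u(f+\chi),
\end{equation}
and orthogonality to the gauge orbit is the imaginary part.

Let $\chi_0$ be a smooth function equal to $-f$ near infinity. By the invertibility of $\De-e^u$, equation (\ref{chi}) has a unique solution in $\chi_0+W^{2,2}$. Its real part is $-\frac12\dot H$, and it minimizes the convex functional in (\ref{metric}). We define $g$ to be four times the $L^2$ metric, so that
\[
g_P(Q)=4\int\big(|\dot\phi|^2+|\dot A|^2\big)=4\int\big(e^u|f+\chi|^2+4|\pb\chi|^2\big).
\]
As $\nabla\chi\in L^2$, Plancherel's theorem gives $4\int|\pb\chi|^2=\int|\nabla\chi|^2$, and we obtain (\ref{metric}). For a translation with velocity $1$ we have $\eta=-\p u$ and $h=w$, so $g_P(Q)=\int E=4\pi N$.

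\begin{thebibliography}{99}

\bibitem{AGS08}
L.~Ambrosio, N.~Gigli, and G.~Savar\'e,
\emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures},
2nd ed., Birkh\"auser, 2008.

\bibitem{Bo05}
S.~Bolognesi,
\emph{Domain walls and flux tubes},
Nuclear Phys. B \textbf{730} (2005), 127--149.

\bibitem{BCGK14}
S.~Bolognesi, C.~Chatterjee, S.~B.~Gudnason, and K.~Konishi,
\emph{Vortex zero modes, large flux limit and Ambj{\o}rn--Nielsen--Olesen magnetic instabilities},
J. High Energy Phys. \textbf{10} (2014), 101.

\bibitem{BoGu06}
S.~Bolognesi and S.~B.~Gudnason,
\emph{Multi-vortices are wall vortices: a numerical proof},
Nuclear Phys. B \textbf{741} (2006), 1--16.

\bibitem{ChMa05}
H.-Y.~Chen and N.~S.~Manton,
\emph{The K\"ahler potential of abelian Higgs vortices},
J. Math. Phys. \textbf{46} (2005), 052305.

\bibitem{De82}
J.-P.~Demailly,
\emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete},
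Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

\bibitem{Gu90}
B.~Gustafsson,
\emph{On quadrature domains and an inverse problem in potential theory},
J. Analyse Math. \textbf{55} (1990), 172--216.

\bibitem{HKLR87}
N.~J.~Hitchin, A.~Karlhede, U.~Lindstr\"om, and M.~Ro\v cek,
\emph{Hyperk\"ahler metrics and supersymmetry},
Comm. Math. Phys. \textbf{108} (1987), 535--589.

\bibitem{JaTa80}
A.~Jaffe and C.~H.~Taubes,
\emph{Vortices and Monopoles},
Birkh\"auser, 1980.

\bibitem{KiSt80}
D.~Kinderlehrer and G.~Stampacchia,
\emph{An Introduction to Variational Inequalities and Their Applications},
Academic Press, 1980.

\bibitem{LPS19}
J.-G.~Liu, R.~L.~Pego, and D.~Slep\v cev,
\emph{Least action principles for incompressible flows and geodesics between shapes},
Calc. Var. Partial Differential Equations \textbf{58} (2019), 179.

\bibitem{Ma82}
N.~S.~Manton,
\emph{A remark on the scattering of BPS monopoles},
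Phys. Lett. B \textbf{110} (1982), 54--56.

\bibitem{MaSp03}
N.~S.~Manton and J.~M.~Speight,
\emph{Asymptotic interactions of critically coupled vortices},
Comm. Math. Phys. \textbf{236} (2003), 535--555.

\bibitem{PeWe20}
A.~A.~Penin and Q.~Weller,
\emph{What becomes of giant vortices in the abelian Higgs model},
Phys. Rev. Lett. \textbf{125} (2020), 251601.

\bibitem{Pe18}
R.~Peyre,
\emph{Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance},
ESAIM Control Optim. Calc. Var. \textbf{24} (2018), 1489--1501.

\bibitem{Ri09}
E.~Rio,
\emph{Upper bounds for minimal distances in the central limit theorem},
Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{45} (2009), 802--817.

\bibitem{Sak82}
M.~Sakai,
\emph{Quadrature Domains},
Lecture Notes in Math. 934, Springer, 1982.

\bibitem{Sak98}
M.~Sakai,
\emph{Sharp estimates of the distance from a fixed point to the frontier of a Hele-Shaw flow},
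Potential Anal. \textbf{8} (1998), 277--302.

\bibitem{Sam92}
T.~M.~Samols,
\emph{Vortex scattering},
Comm. Math. Phys. \textbf{145} (1992), 149--179.

\bibitem{SaSe04}
E.~Sandier and S.~Serfaty,
\emph{A product-estimate for Ginzburg--Landau and corollaries},
J. Funct. Anal. \textbf{211} (2004), 219--244.

\bibitem{SoTs06}
M.~Sodin and B.~Tsirelson,
\emph{Random complex zeroes, II. Perturbed lattice},
Israel J. Math. \textbf{152} (2006), 105--124.

\bibitem{St94}
D.~Stuart,
\emph{Dynamics of abelian Higgs vortices in the near Bogomolny regime},
Comm. Math. Phys. \textbf{159} (1994), 51--91.

\bibitem{Ta80}
C.~H.~Taubes,
\emph{Arbitrary $N$-vortex solutions to the first order Ginzburg--Landau equations},
Comm. Math. Phys. \textbf{72} (1980), 277--292.

\end{thebibliography}

\end{document}
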